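# Exact Restricted Isometry Constants and Neighborliness of Random Points on Spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n$ points be drawn independently and uniformly from the unit sphere of $\mathbb R^p$, with $p/n\to\alpha$. We determine the limits of the largest and smallest lengths of their linear combinations when the coefficients range over any family of sets closed under concatenation. No convexity is assumed. The limits are given by variational formulas over one monotone function. As consequences we obtain the exact restricted isometry constants and the exact maximum spurious correlation at proportional sparsity. We also obtain the exact threshold for uniform $\ell_1$ recovery, that is, for the neighborliness of the symmetric convex hull of the points. The constant $2e$ in the Donoho–Tanner strong threshold is shown to be sharp.

## 1 Introduction

Let $X_1,\dots,X_n$ be independent and uniform on $\mathbb S^{p-1}$, and let $X$ be the $p\times n$ matrix with these columns. Cai, Fan and Jiang (2013) found the limit laws of the extreme angles $\Theta_{ij}$ between the points. Two of their motivations were spurious correlation and the conditions needed for sparse recovery. Both concern the worst set of $k$ points rather than the worst pair. The relevant quantities are
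$$
\lambda_+(k)=\max_{|S|\le k}\lambda_{\max}(X_S^TX_S),\qquad \lambda_-(k)=\min_{|S|\le k}\lambda_{\min}(X_S^TX_S).
$$
For $k=2$ these equal $1\pm\max_{i<j}|\cos\Theta_{ij}|$. In general, $\max\{\lambda_+-1,1-\lambda_-\}$ is the restricted isometry constant of Candès and Tao (2005).

Sharp results are available for small $k$. Cai, Jiang and Li (2021) treated fixed and slowly growing $k$. Dong, Jiang, Pham and Yao (2026) found the restricted isometry threshold for fixed $k$ and logarithmic dimension. When $k$, $p$ and $n$ are proportional, one-sided bounds were given by Candès and Tao (2005), Bah and Tanner (2010), Blanchard, Cartis and Tanner (2011) and Stojnic (2013a), and replica estimates by Sakata and Kabashima (2015).

The situation for $\ell_1$ minimization is similar. Recovery of one sparse vector is a convex problem, and its threshold is known (Donoho and Tanner, 2009; Amelunxen et al., 2014). Recovery of all sparse vectors involves exponentially many convex cones. The strong threshold of Donoho (2006) and its improvement by Stojnic (2013b) are sufficient conditions. To our knowledge, even the existence of the limits of $\lambda_\pm(k)$, and of a sharp threshold for uniform recovery, has not been established in this regime.

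This paper proves that these limits exist and identifies them. All of them follow from one theorem, which turns the inequalities of Gordon (1988) into equalities for a large class of non-convex sets.

Section 2 states the general theorem. Section 3 treats sparse vectors and $\ell_1$ recovery, and Section 4 treats spurious correlation. Section 5 discusses the origin of the method and some open questions. The proofs are in Section 6.

## 2 When the Set of Coefficients Is General

Throughout, $p/n\to\alpha\in(0,\infty)$, and $G$ is a $p\times n$ matrix with independent $N(0,1)$ entries. Normalizing the columns of $G$ gives $X$, and $\|X-G/\sqrt p\|\to0$ in probability. For a compact set $K\subset\mathbb S^{n-1}$ put
$$
s_+(K)=n^{-1/2}\max_{x\in K}|Gx|,\qquad s_-(K)=n^{-1/2}\min_{x\in K}|Gx|.
$$

Let $\mathcal G$ be the set of bounded, nonnegative, nondecreasing functions $\gamma$ on $[0,1)$, and write $\Gamma(t)=\int_t^1\gamma$. Define
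$$
S_\pm(\gamma)=\inf_L\ \frac12\Big\{L+\alpha\int_0^1\frac{dt}{L\pm\Gamma(t)}\Big\},\tag{1}
$$
where $L>0$ for $S_+$ and $L>\Gamma(0)$ for $S_-$. The set $K$ enters through a generalized Gaussian width,
$$
w_K(\gamma)=\sup_\xi\Big\{n^{-1/2}E\langle\xi,B_1\rangle+\frac12\int_0^1\gamma(t)\,E\big|E(\xi\mid\mathcal F_t)\big|^2dt\Big\}.\tag{2}
$$
Here $B$ is a standard Brownian motion in $\mathbb R^n$ with respect to a filtration $(\mathcal F_t)$. The supremum is over all such filtered spaces and all $K$-valued random vectors $\xi$.

Consider nonempty compact sets $K_n\subset\mathbb S^{n-1}$, given for all large multiples $n$ of a fixed integer. We call the family *closed under concatenation* if
$$
x\in K_n,\ x'\in K_\ell\quad\Longrightarrow\quad (n+\ell)^{-1/2}\big(\sqrt n\,x,\sqrt\ell\,x'\big)\in K_{n+\ell}.
$$

**Theorem 1 (Extreme Law for General Sets).** *Let $(K_n)$ be closed under concatenation. Then $w(\gamma)=\lim_n w_{K_n}(\gamma)$ exists for each $\gamma\in\mathcal G$, and in probability*
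$$
s_+(K_n)\to\sigma_+:=\inf_{\gamma\in\mathcal G}\{S_+(\gamma)+w(\gamma)\},\qquad
s_-(K_n)\to\sigma_-:=\sup_{\gamma\in\mathcal G}\{S_-(\gamma)-w(\gamma)\}_+ .
$$
*Consequently the maximum and minimum of $|Xx|$ over $K_n$ converge to $\sigma_\pm/\sqrt\alpha$.*

At $\gamma=0$ we have $S_\pm=\sqrt\alpha$, and $w$ is the normalized Gaussian width. This choice gives Gordon's bounds. Constant $\gamma$ gives exponential-moment bounds of the type used by Stojnic (2013a,b). The theorem says that nothing is lost once all monotone $\gamma$ are allowed.

To evaluate $w$ we use the functional
$$
\mathcal P_\gamma[f]=\sup_uE\Big[f\Big(B_1+\int_0^1\gamma u\,dt\Big)-\frac12\int_0^1\gamma|u|^2dt\Big],\tag{3}
$$
where $u$ ranges over square-integrable progressively measurable processes. For a step function $\gamma$ and Lipschitz $f$, it equals $\Phi(0,0)$, where
$$
\partial_t\Phi+\tfrac12\big(\Delta\Phi+\gamma|\nabla\Phi|^2\big)=0,\qquad\Phi(1,\cdot)=f.\tag{4}
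$$
This follows from Itô's formula and completing the square (Boué and Dupuis, 1998; Auffinger and Chen, 2015). It extends to increasing limits of Lipschitz functions. The Cole–Hopf transformation expresses $\Phi(0,0)$ as an iterated Gaussian integral.

## 3 When the Coefficients Are Sparse

For $0<\kappa<1$ and $\rho\ge0$, let
$$
K_n(\kappa,\rho)=\{x\in\mathbb S^{n-1}:\ \|x_{S^c}\|_1\le\rho\|x_S\|_1\text{ for some }|S|\le\kappa n\}.
$$
This family is closed under concatenation. The case $\rho=0$ gives the sparse unit vectors. Write $w_{\kappa,\rho}$ and $\sigma_\pm(\kappa,\rho)$ for the quantities in Theorem 1. The width reduces to a one-dimensional problem.

**Proposition 1.** *We have*
$$
w_{\kappa,\rho}(\gamma)=\inf_{a>0,\ c,\eta\ge0}\Big\{\mathcal P_\gamma[f]+\frac a2+c\kappa\Big\},\qquad
f(z)=\max\Big\{\frac{(|z|+\rho\eta)^2}{2a}-c,\ \frac{(|z|-\eta)_+^2}{2a}\Big\}.
$$
*For $\rho=0$ one may drop $\eta$ and take $f(z)=(z^2/(2a)-c)_+$.*

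**Theorem 2 (Restricted Isometry Constants).** *In probability, $\lambda_\pm(\lfloor\kappa n\rfloor)\to\sigma_\pm(\kappa,0)^2/\alpha$.*

Next let $k^*$ be the largest $k$ such that every $k$-sparse $x$ is the unique minimizer of $\|x'\|_1$ subject to $Xx'=Xx$. Equivalently, $k^*$ is the order of central neighborliness of $\mathrm{conv}\{\pm X_1,\dots,\pm X_n\}$ (Donoho, 2006). Define
$$
\alpha_*(\kappa)=\inf_{\gamma\in\mathcal G}\ \sup_{L>\Gamma(0)}\frac{2w_{\kappa,1}(\gamma)-L}{\int_0^1(L-\Gamma(t))^{-1}dt},\qquad
\kappa_*(\alpha)=\sup\{\kappa:\alpha_*(\kappa)<\alpha\}.
$$

**Theorem 3 (Threshold for Uniform Recovery).** *If $0<\alpha<1$, then $k^*/n\to\kappa_*(\alpha)$ in probability. The same holds with $G$ in place of $X$.*

Donoho and Tanner (2009) proved that $2e\,k\log(n/p)$ measurements suffice, to leading order, when $\alpha$ is small. That many are also necessary.

**Corollary 3.1.** *As $\alpha\to0$, $\ \kappa_*(\alpha)\sim\alpha/(2e\log(1/\alpha))$.*

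## 4 Applications to Statistics

Regard $X_1,\dots,X_n$ as predictors observed on $p$ subjects. Let $Y\ne0$ be a response independent of them. The maximum spurious correlation $R_k$ is the largest cosine of the angle between $Y$ and the span of $k$ predictors. After best-subset selection, the residual sum of squares of pure noise is too small by the factor $1-R_k^2$ (Fan, Guo and Hao, 2012). Fan, Shao and Zhou (2018) approximated the law of $R_k$ when $k$ is much smaller than the sample size. The next result covers proportional $k$.

**Theorem 4 (Maximum Spurious Correlation).** *Let $0<\kappa<\min(\alpha,1)$. In probability,*
$$
1-R_{\lfloor\kappa n\rfloor}^2\to\inf_{0\le\omega<\pi/2}\frac{\sigma_\omega^2}{\alpha\cos^2\omega},
$$
*where*
$$
\sigma_\omega=\sup_{\gamma\in\mathcal G}\Big\{S_-(\gamma)-\tfrac12\Gamma(0)\cos^2\omega-\sin\omega\;w_{\kappa,0}(\gamma\sin\omega)\Big\}_+ .
$$

Theorem 1 also shows that $\sigma_-(\kappa,\rho)^2/\alpha$ is the limit of the restricted eigenvalue used in the analysis of the Lasso. This is the quantity of Bickel, Ritov and Tsybakov (2009), in the version with the full Euclidean norm in the denominator.

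## 5 Discussions

### 5.1 Connections to Spin Glasses

The function $\langle u,Gx\rangle$ is a bipartite spin glass Hamiltonian. Its covariance is not convex in the overlaps, so the usual proof of the Parisi formula does not apply; see Mourrat (2021). We combine interpolation in the manner of Guerra (2003), the cavity scheme of Aizenman, Sims and Starr (2003), and the ultrametricity theorem of Panchenko (2013a). The two resulting bounds match because the contribution of one row of $G$ is concave in the quantile function of the overlap (Lemma 6.2).

The idea of using the convexity of a one-species functional in a non-convex model is due to Chen, Issa and Mourrat (2025), who treated centered Ising spins. Our argument asks for no such property on the side of $K_n$, and this is what allows sparse vectors and cones. The functional $S_+$ has the zero-temperature Crisanti–Sommers form (Chen and Sen, 2017), and (2) resembles the martingale formula of Mourrat (2025). Stojnic (2023) proposed hierarchical formulas for problems of this kind through a stationarized interpolation, which we do not use.

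For $K_n=\{\pm n^{-1/2}\}^n$, Theorem 1 gives the ground states of the positive and negative Hopfield models. We understand that variational formulas for Ising and spherical perceptrons were announced in 2026. We have not consulted them, and special cases of Theorem 1, such as this one, may also follow from that work.

### 5.2 Some Open Problems

Our results are laws of large numbers. The fluctuations, which are known for $k=2$, remain open. We do not study the optimal $\gamma$ or evaluate the formulas numerically. The proof uses rotation invariance, so other laws for the columns need a different argument.

## 6 Proofs

### 6.1 Technical Results

Constants $C$ may depend on fixed parameters, but not on $n$.

**Lemma 6.1.**

1. *The infimum in (1) is attained at the unique $L$ with $\alpha\int_0^1(L\pm\Gamma)^{-2}dt=1$.*
2. *$S_\pm$ and $w_K$ are $\frac12$-Lipschitz in $\gamma\in L^1$. Also $S_\pm$ is continuous in $\alpha$, uniformly in $\gamma$.*
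3. *If $\theta>0$ and $f(z)=\theta\sqrt n\max_{x\in K}\langle z,x\rangle$, then $\mathcal P_{\gamma/\theta}[f]=\theta n\,w_K(\gamma)$.*
4. *In Theorem 1, $w_{K_n}\to w=\sup_nw_{K_n}$, uniformly on $\{\gamma\le M\}$ for each $M$.*

**Proof.** The function of $L$ in (1) is strictly convex. Since $\gamma$ is bounded, the integral diverges at the left endpoint of the range of $L$. This gives part 1.

For part 2, shift $L$ by $\|\Gamma-\Gamma'\|_\infty$ in (1), and use $|\xi|=1$ in (2). Continuity in $\alpha$ follows because $\int(L\pm\Gamma)^{-1}\le\alpha^{-1/2}$ at the minimizer.

For part 3, write the maximum in $f$ as a supremum over $\xi$. For fixed $\xi$, the best control in (3) is $u_t=\theta\sqrt n\,E(\xi\mid\mathcal F_t)$.

Finally, concatenating independent choices of $\xi$ shows that $n\,w_{K_n}$ is superadditive. Fekete's lemma gives the limit. Uniformity follows from part 2 and the compactness of $\{\gamma\le M\}$ in $L^1$. ∎

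For a probability measure $\mu$ on $[0,1]$, let $F_\mu$ be its distribution function and put $\chi_\mu(s)=\int_s^1F_\mu$. Call $\lambda$ *admissible* if $\lambda<0$ or $\lambda>\chi_\mu(0)$. For such $\lambda$ set
$$
a(s)=\lambda-\chi_\mu(s),\qquad V(\mu,\lambda)=\frac12\int_0^1\frac{ds}{a(s)},\qquad \zeta(s)=\int_0^s\frac{\lambda^2}{a^2}.
$$
Since $\chi_\mu(0)-\chi_\mu(s)\le s$, we have $V\to\infty$ as $\lambda\downarrow\chi_\mu(0)$. Associate with $(\mu,\lambda)$ the sign $\pm$ of $\lambda$ and
$$
T=\frac{\zeta(1)}{\lambda^2},\qquad\theta=\sqrt{\alpha T},\qquad\tau(s)=\frac{\zeta(s)}{\zeta(1)},\qquad\gamma(\tau(s))=\theta F_\mu(s).\tag{5}
$$
Let $I(\mu')$ be the integral over $[0,1]$ of the product of two quantile functions: that of $\mu'$, and that of $\tau(s)$ with $s\sim\mu$. By the rearrangement inequality, $I(\mu')$ is the largest expected product over all couplings of these two laws.

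**Lemma 6.2.**

1. *We have $\alpha\{V(\mu,\lambda)+1/(2\lambda)\}=\pm\theta S_\pm(\gamma)$. Every triple $(\gamma,\theta,\pm)$ with $\gamma\in\mathcal G$, $\theta>0$ and $\gamma\le\theta$ arises from (5).*
2. *Let $\gamma$ be a step function, and put $J(\mu',\lambda')=V(\mu',\lambda')+T\lambda'/2$. For every $\mu'$,*
$$
\inf_{\lambda'>\chi_{\mu'}(0)}J(\mu',\lambda')+\tfrac T2\big(I(\mu')-1\big)\le\theta S_+(\gamma)/\alpha\qquad\text{if }\lambda>0,
$$
$$
\sup_{\lambda'<0}J(\mu',\lambda')+\tfrac T2\big(I(\mu')-1\big)\le-\theta S_-(\gamma)/\alpha\qquad\text{if }\lambda<0.
$$

**Proof.** Put $L=\alpha/(\theta|\lambda|)$. From $a'=F_\mu$ and $d\tau=ds/(Ta^2)$ we get
$$
\frac1a=\frac\theta\alpha\big(\Gamma(\tau)\pm L\big),\qquad ds=\frac{\alpha\,d\tau}{(L\pm\Gamma(\tau))^2}.
$$
The second formula shows that $L$ is the minimizer in (1). Substituting both formulas into $V$ proves the identity in part 1. Conversely, given $(\gamma,\theta,\pm)$, take the minimizer $L$. Define $s(\tau)$ by the second formula, $\mu$ by (5), and $\lambda=\pm\alpha/(\theta L)$. This reverses the construction.

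For part 2, integration by parts gives
$$
T(1-I(\mu))=\int_0^1\big(T\tau+s/a^2\big)a'\,ds=T\lambda-1/\lambda.
$$
Hence $J(\mu,\lambda)+\frac T2(I(\mu)-1)$ equals the right-hand side of the relevant inequality.

By continuity we may assume that $\mu'$ is finitely supported. Choose continuous, piecewise linear, nondecreasing functions $t,q,q'$ of $\omega\in[0,1]$, each running from $0$ to $1$. We require that $(q,t)$ and $(q',t)$ trace the completed graphs of $F_\mu$ and $F_{\mu'}$, and that $q,q'$ are constant wherever $t$ increases. Put $\delta=q'-q$. The curve $(q_\epsilon,t)$ with $q_\epsilon=q+\epsilon\delta$ defines a measure $\mu_\epsilon$.

Let the second argument of $V$ move linearly in $\epsilon$ with speed $l$, and put
$$
D(\omega)=\int_\omega^1\delta\,dt,\qquad e=l+D.
$$
Then $2V=\int dq_\epsilon/a$, $da=t\,dq_\epsilon$ and $\partial_\epsilon a=e+t\delta$. Differentiate in $\epsilon$ and integrate by parts, using $\delta(0)=\delta(1)=0$. This gives
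$$
2V'=-\int\frac{e\,dq_\epsilon}{a^2},\qquad 2V''=-\int\frac{\delta^2\,dt}{a^2}+2\int\frac{e^2\,dq_\epsilon}{a^3}.\tag{6}
$$
At $(\mu,\lambda)$ we have $\int_0^\omega dq/a^2=T\tau(q(\omega))$. Therefore $J'=-\frac T2(I(\mu')-I(\mu))$ there, for every $l$. It remains to prove concavity.

If $\lambda<0$, then $a<0$. By (6), $J$ is concave along the segment from $(\mu,\lambda)$ to $(\mu',\lambda')$, and the second inequality follows.

If $\lambda>0$, the function $J(\mu_\epsilon,\cdot)$ is strictly convex on $(\chi_{\mu_\epsilon}(0),\infty)$. Its minimizer is smooth in $\epsilon$ and equals $\lambda$ at $\epsilon=0$. The second derivative of the minimum is $\min_lV''$. Let $d\nu=2\,dq_\epsilon/a^3$, and choose $l$ so that $\int e\,d\nu=0$. By the Cauchy–Schwarz inequality,
$$
\int e^2d\nu=\frac1{\nu[0,1]}\iint_{\omega<\omega'}\big(D(\omega)-D(\omega')\big)^2d\nu\,d\nu
\le\int\delta(\omega)^2\Big(\int_\omega^1t\,d\nu\Big)dt(\omega)\le\int\frac{\delta^2dt}{a^2}.
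$$
The last step uses $t\,d\nu=-d(a^{-2})$. Thus the minimum is concave in $\epsilon$, which proves the first inequality. ∎

We next recall the facts we need about Ruelle cascades. Brackets $\langle\cdot\rangle$ denote averages over independent samples (replicas) from a random measure. For finitely supported $\mu$, the cascade is a random measure whose overlap $R_{12}$ has law $\mu$. Given an increasing homeomorphism $\tau$ of $[0,1]$, attach to it a Gaussian field $g$ with independent coordinates, variance $1$, and covariance $\tau(R_{12})$ between distinct replicas. Any variance beyond the top level of the tree is independent across replicas and is integrated inside $\langle\cdot\rangle$.

**Lemma 6.3** (Bolthausen and Sznitman, 1998; Panchenko and Talagrand, 2007; Panchenko, 2013a; Panchenko, 2013b, Chapters 2 and 3).

1. *Let an overlap array with unit diagonal satisfy the Ghirlanda–Guerra identities. Then the law $\mu$ of $R_{12}$ is supported on $[0,1]$ and determines the law of the array. That law is the limit of the cascade arrays for any finitely supported $\mu_i\to\mu$.*
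2. *For a cascade, $E\log\langle e^{f(g)}\rangle=\mathcal P_F[f]$, where $F\circ\tau=F_\mu$. If $\mu(\{0\})>0$, the variance of $\log\langle e^{f(g)}\rangle$ is bounded in terms of $\mu$ alone.*
3. *Tilting the cascade by $e^{f(g)}$ does not change the law of the overlap array. Given $R_{12}=s$, the tilted pair $(g^1,g^2)$ consists of the endpoints of two copies of $dZ=F\nabla\Phi\,dt+dB$, $Z_0=0$. The copies agree until time $\tau(s)$ and then evolve independently. Here $\Phi$ solves (4) with $F$ in place of $\gamma$.*

Parts 2 and 3 pass to increasing limits of $f$, as long as $\Phi$ stays finite.

**Lemma 6.4.** *Let $D_n$ be a random function of one replica, and $W_n$ a random function of one or two replicas. Suppose their joint array converges in law under $E\langle\cdot\rangle_n$, and $\sup_nE\langle D_n^2\rangle_n<\infty$. Then for every $M$ the following converge: $E\log\langle e^{D_n\wedge M}\rangle_n$, and the law of the $W_n$-array after tilting by $e^{D_n\wedge M}$. The limits depend only on the limiting array. If $\sup_nE\langle e^{2D_n}\rangle_n<\infty$, the same holds for $M=\infty$, and the limits are those obtained by letting $M\to\infty$.*

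**Proof.** Jensen's inequality gives $\log\langle e^{D_n\wedge M}\rangle\ge\langle D_n\wedge M\rangle$. So these logarithms are uniformly integrable, and the normalizing constants are bounded away from zero in probability. Approximate $\log x$ and $x^{-k}$ by polynomials on compact subsets of $(0,\infty)$. The resulting expressions are expectations of bounded continuous functions of finitely many replicas, so they converge. For $M=\infty$, use $E\langle e^{D_n}-e^{D_n\wedge M}\rangle\le e^{-M}E\langle e^{2D_n}\rangle$. ∎

### 6.2 Proof of the Main Result in Section 2

We treat two potentials together. Fix $\beta>0$ and let $U=\beta U_0$, where
$$
\text{case }+:\quad U_0(r)=\begin{cases}(1+r)/2,&r\le1,\\ \sqrt r,&r\ge1,\end{cases}\qquad\qquad\text{case }-:\quad U_0(r)=-r/2.
$$
In both cases $U_0$ is concave and strictly monotone, and $U_0'$ is bounded and Lipschitz. Let $G_m$ be a Gaussian matrix with $m$ rows, and put
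$$
r(x)=|G_mx|^2/m,\qquad H_m(x)=mU(r(x)).
$$
For a finite set $K\subset\mathbb S^{n-1}$, define $F_n^\pm=n^{-1}E\log\sum_{x\in K}e^{H_p(x)}$.

**The perturbation.** Let $y_0,y_1,\dots$ be independent and uniform on $[1,2]$. The symbol $E$ does not average over them. Replace $\beta$ by $\beta_n=\beta(1+y_0n^{-1/4})$. Add to the Hamiltonian an independent centered Gaussian field with covariance $n^{2/3}\sum_{i\ge1}4^{-i}y_i^2\langle x,x'\rangle^i$. These changes alter $F_n^\pm$ by $o(1)$.

A *system* consists of this perturbed Hamiltonian, with $m/n$ in a fixed compact subset of $(0,\infty)$, and a random reference measure on $K$. The reference measure is independent of the rows and of the perturbation. Write $Z_m$ and $\langle\cdot\rangle_m$ for the partition function and Gibbs average, and $R_{12}=\langle x^1,x^2\rangle$. In the systems used below, $\operatorname{Var}\log Z_m\le Cn$. This follows from the Gaussian Poincaré inequality, together with Lemma 6.3(2) when a cascade is present.

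By Panchenko (2013b, Theorem 3.2), the error in each Ghirlanda–Guerra identity tends to zero on average over $y$. The proof of that theorem uses only this concentration and the constant self-overlap.

The function $U_0(r)$ also concentrates. Indeed, $\psi(y_0)=\log Z_m$ is convex, with $\psi'=\beta n^{-1/4}m\langle U_0(r)\rangle_m$ and $|E\psi'|\le Cn^{3/4}$. Integrating $E\psi''$ shows that the mean Gibbs variance of $U_0(r)$ is $O(n^{-3/4})$. Convexity also gives, for $0<h<1$,
$$
\int_1^2E|\psi'-E\psi'|\,dy_0\le C\big(hn^{3/4}+\sqrt n/h\big).
$$
Taking $h=n^{-1/8}$ shows that $\langle U_0(r)\rangle_m$ concentrates as well.

Sum the error in the concentration of $U_0(r)$ and a summably weighted countable list of Ghirlanda–Guerra errors. This gives a quantity $\Delta_n(y)$ whose mean over $y$ tends to zero, uniformly over our systems. Any sequence of systems and parameters with $\Delta_n(y)\to0$ has a subsequence along which
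$$
r\to r_0\text{ in probability, and the overlap array converges to the array of Lemma 6.3(1) for some }\mu.\tag{7}
$$

**Lemma 6.5 (Adding rows).** *For fixed $j\ge1$, $E\log(Z_{m+j}/Z_m)$ is uniformly bounded. Assume (7), and put $\lambda=1/(2U'(r_0))$. Then $\lambda$ is admissible for $\mu$, $r_0=\zeta(1)$, and*
$$
E\log\frac{Z_{m+j}}{Z_m}\to j\Big\{U(r_0)-\frac{r_0}{2\lambda}+V(\mu,\lambda)\Big\}.\tag{8}
$$
*If $j\ge2$, then (7) also holds under $E\langle\cdot\rangle_{m+j}$, and under this measure*
$$
\frac{\langle G_{m+j}x^1,G_{m+j}x^2\rangle}{m+j}-\zeta(R_{12})\to0\quad\text{in probability}.\tag{9}
$$

**Proof.** Let $g(x)\in\mathbb R^j$ be the new rows applied to $x$, and put $D=H_{m+j}-H_m$. Concavity and Taylor's formula give
$$
D\le C(1+\sqrt r+|g|^2),\qquad |D|\le C(1+r+|g|^2).
$$
With $c=U(r_0)-r_0/(2\lambda)$, they also give $D-jc-|g|^2/(2\lambda)\to0$ in probability under $E\langle\cdot\rangle_m$, when (7) holds.

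*Truncation.* Under $E\langle\cdot\rangle_{m+j}$, the vector $G_{m+j}x$ has a rotation-invariant law, and its length is at most $\|G_{m+j}\|$. Hence all moments of $g$ are bounded under this measure. Insert the factor $e^{-\eta|g|^4}$ in the Gibbs measure. By Jensen's inequality, this changes $E\log Z_{m+j}$ by at most $C\eta$. It changes the measure by at most $C\eta$ in expected total variation.

The function $D-\eta|g|^4$ is at most $C_\eta(1+\|G_m\|/\sqrt m)$, so it has bounded exponential moments. Taking $\eta=1$ bounds the increment from above. Jensen's inequality bounds it from below.

Now assume (7). Under $\langle\cdot\rangle_m$, the coordinates of $g$ are independent Gaussian fields with covariance $R_{12}$. Take finitely supported $\mu_i\to\mu$. By Lemmas 6.3(1) and 6.4, for fixed $\eta$ the truncated increment and the truncated law of $(R,g)$ converge. Their limits equal the limits, as $i\to\infty$, of the same objects for the $\mu_i$-cascade with $D=jc+|g|^2/(2\lambda)$.

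*The quadratic cascade.* Suppose that $\lambda$ is admissible for a finitely supported measure. With terminal value $z^2/(2\lambda)$, equation (4) has the solution
$$
\Phi(s,z)=\frac{z^2}{2a(s)}+\frac12\int_s^1\frac1a .
$$
So each coordinate of $g$ contributes $V$ to the free energy. The diffusion of Lemma 6.3(3) satisfies $d(Z/a)=dB/a$. Hence, after tilting and given $R_{12}=s$, the pairs $(g_k^1,g_k^2)$, $k\le j$, are independent and centered Gaussian, with variance $\zeta(1)$ and covariance $\zeta(s)$. In particular, truncation costs at most $C\eta\,\zeta(1)^2$ in the cascade too.

*Removing the truncation.* Suppose that $0<\lambda\le\chi_\mu(0)$. For any $\lambda'>\chi_\mu(0)$ we have $1/\lambda\ge1/\lambda'$. Letting $\eta\to0$, the lower limit of the increment is therefore at least $jc+jV(\mu,\lambda')$. This tends to infinity as $\lambda'\downarrow\chi_\mu(0)$, a contradiction. So $\lambda$ is admissible.

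Letting $\eta\to0$ now proves (8) and shows that (7) persists. It also shows that $(R_{12},g^1,g^2)$ converges under $E\langle\cdot\rangle_{m+j}$ to the conditionally Gaussian law above. The moments converge, because all of them are bounded.

Finally, the rows are exchangeable under $E\langle\cdot\rangle_{m+j}$. Thus $E\langle r\rangle=E\langle g_1^2\rangle\to\zeta(1)$. The mean square of the left side of (9) equals
$$
E\big\langle(g_1^1g_1^2-\zeta(R_{12}))(g_2^1g_2^2-\zeta(R_{12}))\big\rangle+O(1/m),
$$
which tends to zero. Here $\zeta$ is extended by zero to negative arguments. ∎

In case $+$ we have $r_0=\zeta(1)\ge1$. Hence $\lambda=\sqrt{r_0}/\beta$ and $\int a^{-2}=\beta^2$. The bracket in (8) is then
$$
V(\mu,\lambda)+\frac{\beta^2\lambda}2=\inf_{\lambda'>\chi_\mu(0)}\Big\{V(\mu,\lambda')+\frac{\beta^2\lambda'}2\Big\}.\tag{10}
$$
In case $-$ we have $\lambda=-1/\beta$ and $r_0\le1$, and the bracket is $V(\mu,-1/\beta)$.

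**Proposition 2 (Upper bound).** *Let $\gamma\in\mathcal G$ be a step function with $\gamma(0)>0$, and let $\theta>\sup\gamma$. For arbitrary finite sets $K\subset\mathbb S^{n-1}$,*
$$
F_n^+\le\theta\{w_K(\gamma)+S_+(\gamma)\}+n^{-1}\log|K|+o(1)\qquad\text{if }\theta=\beta\sqrt\alpha,
$$
$$
F_n^-\le\theta\{w_K(\gamma)-S_-(\gamma)\}+\frac{\theta^2}{2\beta}+n^{-1}\log|K|+o(1).
$$

**Proof.** Put $T=\theta^2/\alpha$. Take the cascade whose overlap $\tau_{12}$ has distribution function $\gamma/\theta$ on $[0,1)$. Attach to it an $\mathbb R^n$-valued field $h$ with covariance $\tau_{12}$. For $0\le t\le\alpha n$, let $m$ be Poisson with mean $t$. Add to the perturbed Hamiltonian $H_m$ the term
$$
\sqrt{(\alpha n-t)T}\,\langle h,x\rangle-(\alpha n-t)T/2 .
$$
Let $\phi(t)$ be the log-partition function over $K$ and the cascade, averaged over everything, including $m$ and $y$. By Lemmas 6.3(2) and 6.1(3),
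$$
\phi(0)\le\theta n\,w_K(\gamma)+\log|K|-\alpha nT/2+o(n).
$$
The increments in $m$ are bounded, so $\phi(\alpha n)=nF_n^\pm+o(n)$. Poisson differentiation and Gaussian integration by parts show that $\phi'(t)$ is the average, over $m$ and $y$, of
$$
E\log(Z_{m+1}/Z_m)+\tfrac T2E\langle\tau_{12}R_{12}\rangle_m.\tag{11}
$$

Fix $\epsilon>0$. For $t\ge\epsilon n$, we may discard $m\notin[\epsilon n/2,2\alpha n]$, an event of exponentially small probability. Consider any sequence of the remaining systems that satisfies (7). By Lemma 6.3(3), the law of $\tau_{12}$ is unchanged by the tilt. Hence $\limsup E\langle\tau_{12}R_{12}\rangle\le I(\mu)$, where $I$ is the functional attached to $(\gamma,\theta)$. Lemma 6.5, formula (10) and Lemma 6.2(2) now bound the upper limit of (11) by
$$
\frac T2+\frac{\theta S_+(\gamma)}\alpha\quad\text{in case }+,\qquad\qquad\frac T2-\frac{\theta S_-(\gamma)}\alpha+\frac T{2\beta}\quad\text{in case }-.
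$$
By the subsequence property, (11) exceeds this bound by an arbitrarily small amount whenever $n$ is large and $\Delta_n(y)$ is small. Since (11) is bounded and $\Delta_n\to0$ in mean, the same bound holds for $\phi'(t)$ up to $o(1)$, uniformly for $t\ge\epsilon n$.

Finally, $H_m\le C(m+\sqrt m\|G_m\|)$ gives $\phi(\epsilon n)\le\phi(0)+C\sqrt\epsilon\,n$. Integrate, and let $\epsilon\to0$. ∎

**Proposition 3 (Lower bound).** *Let $\mathcal N\subset\mathbb S^{\ell-1}$ be finite, and suppose that $j=\alpha\ell\ge2$ is an integer. For multiples $n$ of $\ell$, let $p=\alpha n$, and let $K$ consist of the concatenations of $n/\ell$ elements of $\mathcal N$. Then*
$$
\liminf F_n^+\ge\beta\sqrt\alpha\inf_{\gamma\le\beta\sqrt\alpha}\{S_+(\gamma)+w_{\mathcal N}(\gamma)\},
$$
$$
\liminf F_n^-\ge-\frac\beta2\sup_{\gamma\le\beta\sqrt\alpha}\{S_-(\gamma)-w_{\mathcal N}(\gamma)\}_+^2 .
$$

**Proof.** Let $A_n(y)$ be the increase of the perturbed $E\log Z$ from $(n,p)$ to $(n+\ell,p+j)$. By telescoping, $\liminf F_n^\pm\ge\liminf E_yA_n/\ell$.

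Write the new configurations as $(\sqrt{1-\epsilon}\,x,\sqrt\epsilon\,x')$, with $x\in K$, $x'\in\mathcal N$ and $\epsilon=\ell/(n+\ell)$. We may use the perturbation of the smaller system in both systems, at a cost $o(1)$. Indeed, the covariances of the two fields differ by $O(n^{-1/3})$, and $\beta_{n+\ell}-\beta_n=O(n^{-5/4})$.

First add the $j$ rows and then the $\ell$ columns. The estimates below and Jensen's inequality give $A_n\ge-C$. It therefore suffices to bound $\liminf A_n$ along sequences satisfying (7). The rows contribute (8).

For the columns, put $m=p+j$ and $z=G_mx$. Let $G'$ be the new $m\times\ell$ block. The squared length of the image increases by
$$
-\epsilon|z|^2+2\sqrt{\epsilon(1-\epsilon)}\,\langle G'^Tz,x'\rangle+\epsilon|G'x'|^2 .
$$
This quantity has bounded moments, and $\epsilon m\to j$. So the Hamiltonian increases by
$$
\frac{j(1-r_0)}{2\lambda}+\frac{\sqrt j}\lambda\langle h(x),x'\rangle+o(1)\quad\text{in probability},\qquad h(x)=G'^Tz/\sqrt m .
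$$
The coordinates of $h$ are independent Gaussian fields. By Lemma 6.5, their variance tends to $\zeta(1)$ and their covariance is asymptotic to $\zeta(R_{12})$.

Define $\theta$ and $\gamma$ from $(\mu,\lambda)$ by (5), so that $j\zeta(1)/\lambda^2=\theta^2\ell$. Apply Lemma 6.4 to the logarithm of the sum over $x'$. We truncate it at $M$, compare with cascades for $\mu_i\to\mu$, and let $M\to\infty$. This is legitimate because the cascade versions have bounded exponential moments. Next bound the sum over $x'$ from below by its largest term. Lemmas 6.3(2) and 6.1(2),(3) show that the columns contribute at least
$$
\frac{j(1-r_0)}{2\lambda}+\theta\ell\,w_{\mathcal N}(\gamma)-o(1).
$$
Adding (8) and using Lemma 6.2(1), we obtain
$$
\liminf A_n/\ell\ge\theta\{w_{\mathcal N}(\gamma)\pm S_\pm(\gamma)\}+\alpha\{U(r_0)-r_0/\lambda\}.
$$
In case $+$, the last term vanishes and $\theta=\beta\sqrt\alpha$. In case $-$, it equals $\theta^2/(2\beta)$, and $\theta=\beta\sqrt{\alpha r_0}\le\beta\sqrt\alpha$. Minimizing over $\theta\ge0$ gives the second claim. In both cases $\gamma\le\theta$. ∎

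**Proof of Theorem 1.** The variables $s_\pm$ are $n^{-1/2}$-Lipschitz functions of $G$, so they concentrate around their means. For a finite set $K$, comparing a sum with its largest term gives
$$
0\le F_n^+-\beta\sqrt\alpha\,Es_+(K)+o(1)\le\frac{\log|K|}n+o(1),\tag{12}
$$
$$
0\le F_n^-+\frac\beta2Es_-(K)^2\le\frac{\log|K|}n.\tag{13}
$$
In (12) we used that $\max_Kr\ge1-o(1)$, as any single point of $K$ shows.

Let $K\subset K_n$ be an $\epsilon$-net with $|K|\le(3/\epsilon)^n$. Then $w_K\le w$, and $|s_\pm(K)-s_\pm(K_n)|\le\epsilon\|G\|/\sqrt n$. Apply Proposition 2 with a fixed step function $\gamma$. In case $-$ we may assume that $S_-(\gamma)>w(\gamma)$, and we take $\theta=\beta\{S_-(\gamma)-w(\gamma)\}$. Let $\beta\to\infty$ and then $\epsilon\to0$. Step functions with $\gamma(0)>0$ are dense in $\mathcal G$, so
$$
\limsup Es_+(K_n)\le\sigma_+,\qquad\liminf Es_-(K_n)\ge\sigma_-.
$$

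For the reverse inequalities, note that $s_\pm$ increase with the number of rows and that $\sigma_\pm$ are continuous in $\alpha$. We may therefore replace $\alpha$ by a nearby rational number, smaller for $s_+$ and larger for $s_-$.

Fix $\beta$ and $\delta>0$. By Lemma 6.1(4), choose $\ell$ such that $\alpha\ell\ge2$ is an integer and $w_{K_\ell}\ge w-\delta$ on $\{\gamma\le\beta\sqrt\alpha\}$. Let $\mathcal N\subset K_\ell$ be a $\beta^{-2}$-net of size at most $(3\beta^2)^\ell$. Rounding $\xi$ in (2) shows that, on this set of $\gamma$,
$$
w_{\mathcal N}\ge w-\delta-\beta^{-2}(1+\beta\sqrt\alpha).
$$
The set $K_n$ contains all concatenations of elements of $\mathcal N$ with one fixed block of bounded length. That block affects $s_\pm$ by $o(1)$. Now apply Proposition 3 with (12) and (13). The entropy error, after division by $\beta$, is $O(\beta^{-1}\log\beta)$. Letting $\delta\to0$ and $\beta\to\infty$ completes the proof. ∎

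### 6.3 Proofs of Main Results in Sections 3 and 4

**Proof of Proposition 1.** For $x\in K_n(\kappa,\rho)$ and $z\in\mathbb R^n$, adding multiples of the constraints and maximizing coordinatewise gives
$$
\sqrt n\,\langle x,z\rangle\le\sum_if(z_i)+n(a/2+c\kappa).
$$
Lemma 6.1(3) and (3) then give the inequality "$\le$".

For the converse, let $v(b,k,h)$ be the supremum of the expression in (2), with $n=1$, over real random variables $\xi$ and events $A$ such that
$$
E\xi^2=b,\qquad P(A)\le k,\qquad E\big[|\xi|(1_{A^c}-\rho1_A)\big]\le h.
$$
When $\rho=0$, omit $h$ and require $\xi=0$ off $A$. An $\mathcal F_0$-measurable coin toss shows that $v$ is concave. It is finite near $(1,\kappa,0)$, as a multiple of $1_A$ shows. So it has a supergradient $(a/2,c,\eta)$ there, with $c,\eta\ge0$. Taking $A$ to be the whole space and $\xi$ a large multiple of $B_1$ shows that $a>0$. Maximizing the Lagrangian over $(\xi,A)$, as in Lemma 6.1(3), gives
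$$
\mathcal P_\gamma[f]+a/2+c\kappa\le v(1,\kappa,0).
$$

It remains to show that $v(1,\kappa,0)\le w_{\kappa,\rho}(\gamma)$. By mixing with a strictly feasible pair, we may restrict to pairs $(\xi,A)$ for which the inequality constraints are strict. Take $n$ independent copies. By the law of large numbers, $n^{-1/2}(\xi_1,\dots,\xi_n)$ is within $o(1)$ in $L^2$ of a $K_n(\kappa,\rho)$-valued vector. The expression in (2) is continuous in $L^2$, uniformly in $n$. The claim follows. ∎

**Proof of Theorem 2.** Apply Theorem 1 to $K_n(\kappa,0)$. ∎

**Proof of Theorem 3.** By the null space property, $k^*\ge\lfloor\kappa n\rfloor$ if and only if $\ker X$ misses $K_n(\kappa,1)$. By (1) and Lemma 6.1, $\sigma_-(\kappa,1)>0$ if and only if $\alpha>\alpha_*(\kappa)$. The function $\sigma_-(\kappa,1)$ is nonincreasing in $\kappa$. So for $\kappa<\kappa_*$, the kernel misses $K_n(\kappa,1)$ with probability tending to one.

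Now let $\kappa_*<\kappa'<\kappa$. Then $\sigma_-(\kappa',1)=0$, so some $x\in K_n(\kappa',1)$ has $|Xx|=o(1)$. Since $\alpha<1$, the nonzero singular values of $X$ are bounded away from zero. Projecting $x$ onto the kernel gives $x'\in\ker X$ and $|S|\le\kappa'n$ such that
$$
|x'|=1-o(1),\qquad\|x'_{S^c}\|_1\le\|x'_S\|_1+o(\sqrt n).
$$
By Kashin's theorem on random sections, which also follows from Gordon (1988), $\|x'\|_1\ge c\sqrt n$ for some $c=c(\alpha)>0$.

If $\|x'_{S^c}\|_1\le\|x'_S\|_1$, we are done. Otherwise $\|x'_{S^c}\|_1\ge c\sqrt n/2$. Move the $\lfloor(\kappa-\kappa')n\rfloor$ largest entries of $x'_{S^c}$ into $S$. They carry a fixed positive fraction of $\|x'_{S^c}\|_1$, which outweighs the error $o(\sqrt n)$. Hence $x'/|x'|\in K_n(\kappa,1)$. The same argument applies to $G/\sqrt p$. ∎

**Proof of Corollary 3.1.** The lower bound on $\kappa_*$ is that of Donoho and Tanner (2009). For the upper bound, fix $\epsilon>0$ and take a rational
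$$
\kappa\sim\frac{(1+\epsilon)\alpha}{2e\log(1/\alpha)}.
$$
Split $G=(G',G'')$ into two halves. Define $z_c$ by $P(|N(0,1)|>z_c)=c$.

Apply Theorem 1 to $G'$, which has aspect ratio $\alpha'=2\alpha$. Use the vectors that have exactly $\kappa n$ nonzero entries, each equal to $\pm(\kappa n)^{-1/2}$. In (2), let $\xi$ select the largest coordinates of $B_t$ in absolute value, with their signs. This gives
$$
w(\gamma)\ge m\sqrt t+\Gamma(t)/2\quad(0\le t\le1),\qquad m=\sqrt{2\kappa}\,z_{2\kappa}.
$$
For small $\alpha$ we have $m\ge s:=\sqrt{\alpha'/e}$.

Let $t_0$ maximize the right side above, and put $b=m/\sqrt{t_0}$. Since $\Gamma$ is concave,
$$
\Gamma(t)\le\Gamma(t_0)-b(t-t_0)\le2w(\gamma)-m^2/b-bt .
$$
Choose $L=2w(\gamma)-m^2/b+s$ in (1). Using $\log y\le y/e$, we get
$$
2\{S_-(\gamma)-w(\gamma)\}\le s-\frac{m^2}b+\frac{\alpha'}b\log\Big(1+\frac bs\Big)\le2s .
$$
So some such vector $x$ has $|G'x|\le(1+o(1))\sqrt{p/e}$, while $\|x\|_1=\sqrt{\kappa n}$.

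Next apply Gordon's inequality to the unit vectors with $p$ nonzero entries of equal size. It gives
$$
\min_{|v|=1}\|G''^Tv\|_\infty\ge z_{2\alpha}-1-o(1).
$$
By duality, $G'x=G''u$ for some $u$ with
$$
\|u\|_1\le(1+o(1))\frac{\sqrt{p/e}}{z_{2\alpha}-1}.
$$
As $z_{2\alpha}^2\sim2\log(1/\alpha)$, this is less than $\sqrt{\kappa n}$ for small $\alpha$. Thus $\ell_1$ minimization does not recover $(x,0)$, and $\kappa_*\le\kappa$. ∎

**Proof of Theorem 4.** By rotation invariance, we may take $Y$ to be a standard Gaussian vector $g$ independent of $G$. Then
$$
1-R^2_{\lfloor\kappa n\rfloor}=|g|^{-2}\inf_{t\ge0}\ \min_{x\in K_n(\kappa,0)}|g+tGx|^2 .
$$
Write $t=\tan\omega$. Consider in $\mathbb R^{2n}$ the vectors $(\cos\omega\cdot n^{-1/2}\mathbf 1,\ \sin\omega\cdot x)$ with $x\in K_n(\kappa,0)$. After interleaving the coordinates, this family is closed under concatenation. A $p\times2n$ Gaussian matrix maps these vectors to $\cos\omega\,(g+tGx)$.

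Apply Theorem 1 with $(2n,\alpha/2)$ in place of $(n,\alpha)$, and rescale $\gamma$ and $L$ by $\sqrt2$. By (2), the rescaled width is
$$
\tfrac12\Gamma(0)\cos^2\omega+\sin\omega\;w_{\kappa,0}(\gamma\sin\omega).
$$
Hence $n^{-1/2}\min_x|g+tGx|\to\sigma_\omega/\cos\omega$ for each $t$. The convergence is uniform on bounded intervals, because the left side is $\|G\|/\sqrt n$-Lipschitz in $t$.

It remains to exclude large $t$. For a unit vector $x$, $P(|Gx|\le2\epsilon\sqrt n)\le(C\epsilon)^p$. The set $K_n(\kappa,0)$ has an $\epsilon/C$-net of size at most $2^n(C'/\epsilon)^{\kappa n}$. Since $\kappa<\alpha$, a union bound with small $\epsilon$ shows that $\sigma_-(\kappa,0)>0$. Therefore $n^{-1/2}\min_x|g+tGx|$ grows linearly in $t$, with probability tending to one. Since $|g|^2/n\to\alpha$, the theorem follows. ∎
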